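# Stable shock formation for symmetric hyperbolic systems in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that short pulses form shocks in every quasilinear symmetric hyperbolic system with a simple, genuinely nonlinear characteristic speed. The result holds for open sets of data and requires no symmetry, no wave-equation structure and no nondegeneracy of the profile. The wave that breaks need not be the fastest one. We obtain the asymptotic lifespan, the blow-up rate and regularity in characteristic coordinates. Applications include fast and slow magnetohydrodynamic waves, nonlinear elasticity and the Einstein–Euler system.

## 1. Introduction

### Previous results

In one space dimension, John [J1] proved gradient blow-up for general genuinely nonlinear systems; see [Hö] for the sharp lifespan. In several dimensions, Sideris [Si] proved breakdown by an argument that does not identify the singularity, and Alinhac [Al2] constructed special local blow-up solutions.

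Stable shock formation without symmetry is known for quasilinear wave equations and compressible Euler flow. This is due to Alinhac [Al3], Christodoulou [Ch], Miao–Yu [MY], Luk–Speck [LS], Buckmaster–Shkoller–Vicol [BSV] and Shkoller–Vicol [SV], among others. Chen–Xie [CX] treated rotating shallow water. Recently Klainerman–Wang–Yang–Yu [KWYY] treated general small irrotational data, and Ding–Xin–Yin [DXY] treated general short pulses for steady potential flow. These equations all have a single wave cone.

For several wave cones, the best results I know are Speck's. They cover a class of systems of two wave equations in which the faster wave breaks [S1], and a scalar transport equation coupled to a slower symmetric hyperbolic subsystem [S2]. For elasticity, magnetohydrodynamics (MHD) and Einstein–Euler, breakdown results are available in plane or radial symmetry [J2, ACY, RS].

Abbrescia and Speck [AS] list the extension to multiple-speed systems, including these three, among the open problems of the subject; see also [Di, Problem C]. Anderson and Luk have announced work in progress on Einstein–Euler [AL]. We prove stable shock formation for general systems.

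### The theorem

Consider
$$
\sum_{\nu=0}^d A^\nu(u)\,\partial_{x_\nu}u=F(u),\qquad x_0=t,\quad x=(x_1,x')\in\mathbb R^d,\quad u\in\mathbb R^n. \tag{1}
$$
The coefficients are smooth near $u=0$, the $A^\nu$ are symmetric, $A^0>0$, and $F(0)=0$. After a linear change of unknown, $A^0(0)=I$. Put $M^i=(A^0)^{-1}A^i$ and $A=A^1(0)$. Let $\lambda_k$ be the distinct eigenvalues of $A$, with orthogonal eigenprojections $\Pi_k$. The index $j$ always runs over $2,\dots,d$, and repeated coordinate indices are summed.

Given $\varphi\in C_c^\infty(\mathbb R^d;\mathbb R^n)$, define the profiles $W_k(t,X)=\Pi_kW_k(t,X)$ by
$$
\partial_tW_k+\Pi_k\big[(dM^1(0)W_k)\partial_1W_k+M^j(0)\partial_jW_k-dF(0)W_k\big]=0,\qquad W_k(0)=\Pi_k\varphi. \tag{2}
$$
This system is symmetric hyperbolic, because $\Pi_k\,dM^1\,\Pi_k=\Pi_k(dA^1-\lambda_k\,dA^0)\Pi_k$ at $0$. Let $T_k\le\infty$ be its lifespan and let $T_*=\min_kT_k$. Call $k$ *critical* if $T_k=T_*$.

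If $\lambda_k$ is simple with unit eigenvector $r_0$, then $W_k=wr_0$, and (2) is a Burgers equation:
$$
\partial_tw+c_j\partial_jw+\gamma w\partial_1w=\kappa w,\qquad w(0)=w_0:=r_0\cdot\varphi .
$$
Here $c_j=r_0\cdot A^j(0)r_0$, $\gamma=d\lambda_k(0)r_0$ and $\kappa=r_0\cdot dF(0)r_0$. Its lifespan is determined by
$$
\tau(T_k)\max(-\gamma\partial_1w_0)=1,\qquad \tau(t)=\int_0^te^{\kappa t'}dt', \tag{3}
$$
with $T_k=\infty$ if there is no solution. In particular $T_k<\infty$ if $\gamma\ne0$, $\kappa\ge0$ and $w_0\not\equiv0$. If $\gamma\neq 0$ and $\kappa<0$, the same holds for a large multiple of $w_0$.

We measure data by
$$\|f\|_s=\sum_{i+|\beta|\le s}\|(X_1\partial_1)^i\partial^\beta f\|_{L^2}.$$
On functions supported in a fixed ball, this is equivalent to the $H^s$ norm.

**Theorem 1.** *Suppose that $T_*<\infty$ and that $\lambda_k$ is simple for each critical $k$. There exist $s$, $C$ and $\varepsilon_0>0$ with the following property. If $\delta>0$, $U_0\in C_c^\infty$ and $\delta+\|U_0-\varphi\|_s<\varepsilon_0$, then the solution of (1) with*
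$$u(0,x)=\delta\,U_0(x_1/\delta,x')$$
*has a finite lifespan $T$. Moreover:*

**(a)** *$T\to T_*$ as $\delta+\|U_0-\varphi\|_s\to0$.*

**(b)** *$|u|\le C\delta$ for $t<T$, and for $t$ near $T$,*
$$\frac{1}{C(T-t)}\le\|\nabla u(t)\|_{L^\infty}\le\frac{C}{T-t}.$$

**(c)** *For $t$ near $T$, $\nabla u$ is bounded outside disjoint slabs around the planes $x_1=\lambda_kt$, $k$ critical. In each slab there are coordinates $(t,y)$ such that the level sets of $y_1$ are characteristic, and $u$ and $x$ are $C^3$ functions of $(t,y)$ up to $t=T$. The function $\mu=\delta^{-1}\det(\partial x/\partial y)$ is positive for $t<T$, and in at least one slab it has a zero at $t=T$. In each slab*
$$\partial_{x_\nu}u=\mu^{-1}\theta_\nu\, r+O(\delta),$$
*where the $\theta_\nu$ are bounded scalars and $r$ is the unit null vector of the principal symbol at $dy_1$.*

We then say that the solution *forms a shock*. The noncritical eigenvalues may have variable multiplicity, and may lie on both sides of the critical ones. Apart from the hypothesis on $T_*$, the profile $\varphi$ is arbitrary. Section 7 gives the physical applications and an extension to variable coefficients and arbitrary smooth backgrounds.

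The theorem concerns short pulses up to the first singular time. It does not treat data that are small in a high Sobolev norm, or continuation past the shock.

### Method

The starting point is the mechanism in [CX], which builds on [Ch, MY, LS]. For a short pulse, the inverse foliation density $\mu$ stays close to its Burgers value. Also, a quantity transported across the collapsing foliation can exchange a normal derivative for tangential ones. In [CX] that quantity is the potential vorticity. We make this exchange for all $n-1$ transversal components at once.

We use Alinhac's good unknown [Al1] to avoid a loss of derivatives, and Christodoulou's descent scheme [Ch] to remove negative powers of $\mu$. The main task is to show that the power lost at order $m$ does not depend on $m$. The new tool for this is the identity in Lemma 4, which controls faster and slower waves together without diagonalizing the system.

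We use two standard facts. First, (1) is locally well posed with finite propagation speed, and a smooth solution continues as long as $u$ stays in a compact set of admissible states and $\nabla u$ stays bounded [Ma, Chapter 2]. Second, by the method of characteristics, a smooth solution of a scalar Hamilton–Jacobi equation continues as long as its $C^2$ norm stays bounded and its first jet stays in a compact subset of the domain of the Hamiltonian.

## 2. Before the shock time

In this section $t_1\in(T_*/2,T_*)$ and $s\ge2d+2$ are fixed, and constants may depend on them. Throughout the paper, $o(1)$ refers to the limit $\delta+\|U_0-\varphi\|_s\to0$ with all other parameters fixed.

Write $u=\delta U(t,X)$ with $X=(x_1/\delta,x')$. Then
$$
(\partial_t+\delta^{-1}A\partial_1)U=\mathcal N_\delta[U]:=-\sum_{i=1}^dB^i(\delta,U)\partial_iU+\delta^{-1}F(\delta U), \tag{4}
$$
where $B^1=\delta^{-1}(M^1(\delta U)-A)$ and $B^j=M^j(\delta U)$. The coefficients of $\mathcal N_\delta$ are smooth up to $\delta=0$, and (2) reads $\partial_tW_k=\Pi_k\mathcal N_0[W_k]$.

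Set
$$\Gamma=t\partial_t+X_1\partial_1,\qquad [f]_s=\sum_{i+|\beta|\le s}\|\Gamma^i\partial_X^\beta f(t)\|_{L^2},\qquad f^{(k)}(t,X)=f(t,X_1-\lambda_kt/\delta,X').$$
At $t=0$ we have $[f]_s=\|f(0)\|_s$. Also $\Gamma(f^{(k)})=(\Gamma f)^{(k)}$ and
$$
(\partial_t+\delta^{-1}A\partial_1)\Gamma=(\Gamma+1)(\partial_t+\delta^{-1}A\partial_1). \tag{5}
$$

The next lemma is short-pulse geometric optics (compare [AR]) with the extra vector field $\Gamma$.

**Lemma 2.** *For small $\delta+\|U_0-\varphi\|_s$, we have $T>t_1$ and $\sup_{t\le t_1}[U-\sum_kW_k^{(k)}]_s=o(1)$.*

*Proof.* Let $W=\sum_kW_k^{(k)}$. Then
$$
g:=\mathcal N_0[W]-(\partial_t+\delta^{-1}A\partial_1)W=\sum_k\big((I-\Pi_k)\mathcal N_0[W_k]\big)^{(k)}+g_1 .
$$
Here $g_1$ consists of products of two differently shifted profiles. The profiles have compact support, so $g_1=0$ for $t\ge C\delta$.

Solve $(\partial_t+\delta^{-1}A\partial_1)q=g$ with $q(0)=0$:
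$$
\Pi_lq(t,X)=\int_0^t\Pi_lg\big(t',X_1-\lambda_l(t-t')/\delta,X'\big)\,dt'.
$$
The term $k=l$ of $g$ is annihilated by $\Pi_l$. Every other term is nonzero only for $t'$ in a set of length $O(\delta)$. Thus $q=O(\delta)$, with support in $|X_1|\le C/\delta$, $|X'|\le C$, and so $\|q\|_{L^2}=O(\delta^{1/2})$. By (5), the same argument applies to every $\Gamma^i\partial^\beta q$. Hence $W+q$ solves (4) up to an error that is $O(\delta^{1/2})$ in $[\cdot]_s$.

Let $e=U-W-q$, and assume $[e]_s\le1$. Apply $(\Gamma+1)^i\partial^\beta$ to the equation for $e$, and use the energy with symmetrizer $A^0(\delta U)$. By (5), the singular term produces no commutator. The quantities $\partial_tA^0(\delta U)$, $\delta^{-1}\partial_1A^1(\delta U)$ and $\partial_jA^j(\delta U)$ are bounded. The remaining commutators are products of factors of order at most $s$ and total order at most $s+1$, so all factors but one are bounded by Sobolev embedding. Gronwall's inequality gives
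$$[e]_s\le C(\|U_0-\varphi\|_s+\delta^{1/2}).$$
A continuity argument finishes the proof. ∎

Now fix a critical $k$. Make the Galilean change $x\mapsto x-t(\lambda_k,c_2,\dots,c_d)$, which preserves the form of (1). Until Section 6 we may therefore assume
$$\lambda_k=0,\qquad r_0\cdot A^j(0)r_0=0.$$
Put $\ell=\frac{T_*}{8}\min_{l\ne l'}|\lambda_l-\lambda_{l'}|$, or $\ell=1$ if there is only one eigenvalue. Once the other waves have left the slab $|x_1|\le\ell$, time derivatives are controlled there as well.

**Lemma 3.** *At $t=t_1$, all $(t,X)$-derivatives of $U-W_k$ of order at most $s-d$ are $o(1)$ in $L^2\cap L^\infty(\{|\delta X_1|\le\ell\})$.*

*Proof.* Work in the region $T_*/2\le t\le t_1$, $|x_1|\le\ell$, where $x_1=\delta X_1$. For small $\delta$ the other shifted profiles vanish there. Multiplying (4) by $x_1$ gives
$$(x_1-tA)\partial_tU=x_1\mathcal N_\delta[U]-A\Gamma U.$$
On the range of $I-\Pi_k$, the matrix $x_1-tA$ is invertible. Therefore
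$$
\partial_tU=\Pi_k\mathcal N_\delta[U]+(x_1-tA)^{-1}(I-\Pi_k)\big(x_1\mathcal N_\delta[U]-A\Gamma U\big). \tag{6}
$$
We have $AW_k=0$, and $x_1=O(\delta)$ on the support of $W_k$. So $W_k$ satisfies (6) up to a compactly supported error that is $O(\delta)$ with all derivatives. The coefficients in (6) have bounded derivatives with respect to $\partial_t$, $\Gamma$ and $\partial_X$.

We claim that $\partial_t^h\Gamma^i\partial_X^\beta(U-W_k)=o(1)$ in $L^2\cap L^\infty$ for $h+i+|\beta|\le s-d$. For $h=0$ this follows from Lemma 2 and Sobolev embedding. Subtracting the two versions of (6) replaces one $\partial_t$ by one $\Gamma$ or $\partial_X$, so the claim follows by induction on $h$. ∎

## 3. Characteristic coordinates

### Parameters

We will choose, in this order, an even integer $m\ge10$ and small numbers $\eta$, $\varepsilon$, $\sigma$, $\varepsilon_0$. Set $s=m+d$ and $t_1=T_*-\sigma$. The dependence of constants matters:

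- $C_0$ and $c_0$ depend only on the system and $\varphi$. We write $O_0(\cdot)$ for a bound with such a constant.
- $C_m$ may also depend on $m$.
- $C$ and $O(\cdot)$ may also depend on $m$ and $\eta$.

None of them depends on $\varepsilon,\sigma,\delta$ or $U_0$.

Let $S=8(|A|+1)$, with $A$ taken before the Galilean change. Require $\sigma\le\varepsilon$ and $9S\sigma\le\ell/4$. For $t_1\le t\le t_1+9\sigma$ we work on
$$\Omega_t=\{y\in\mathbb R^d:\ |\delta y_1|\le\ell-S(t-t_1)\}.$$
From now on $\partial=(\partial_0,\dots,\partial_d)$ denotes derivatives in $(t,y)$. The indices $a,b$ run over the *tangential* set $\{0,2,\dots,d\}$.

### The equations

For $(u,\xi')$ near $0$, let $\lambda(u,\xi')$ be the simple eigenvalue near $0$ of $M^1(u)-\xi_jM^j(u)$. The function $\Lambda_\delta(v,\xi')=\delta^{-1}\lambda(\delta v,\delta\xi')$ is smooth up to $\delta=0$, and $\Lambda_0(wr_0,\xi')=\gamma w$.

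In Lagrangian form, the Burgers solution is
$$
\bar v=e^{\kappa t}w_0(y)r_0,\qquad \bar\Phi=y_1+\gamma\tau(t)w_0(y),\qquad\bar\mu=\partial_1\bar\Phi .
$$
These functions are smooth for all $t$. They satisfy $\partial_t\bar\Phi=\Lambda_0(\bar v,\nabla'\bar\Phi)$, and $\bar v=W_k(t,\bar\Phi,y')$ for $t<T_*$.

Define $\Phi$, $v$ and $\mu$ by
$$
\partial_t\Phi=\Lambda_\delta(v,\nabla'\Phi),\qquad v=U(t,\Phi,y'),\qquad \Phi(t_1)=\bar\Phi(t_1),\qquad\mu=\partial_1\Phi. \tag{7}
$$
This is a Hamilton–Jacobi equation for $\Phi$, with $y_1$ as a parameter. By finite propagation speed, $v$ and $\Phi-y_1$ vanish for large $|y'|$.

Write $A^\nu=A^\nu(\delta v)$ and
$$
N=A^1-\delta(\partial_a\Phi)A^a=A+\delta\tilde N,\qquad Y=A^a\partial_av-\delta^{-1}F(\delta v).
$$
Here $\tilde N$ is a smooth function of $(\delta,v,\partial_a\Phi)$ up to $\delta=0$. While $\mu>0$, equation (1) becomes
$$
\mu Y+\delta^{-1}N\partial_1v=0. \tag{8}
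$$
By (7), the symmetric matrix $N$ has a one-dimensional kernel. It is spanned by a smooth unit vector $r=r(\delta v,\delta\nabla'\Phi)$. Consequently
$$
r\cdot Y=0,\qquad r\cdot(\partial_1\tilde N)r=0. \tag{9}
$$
The second identity follows by differentiating $Nr=0$.

### Data at time $t_1$

For $|\alpha|\le m$,
$$
\|\partial^\alpha(v-\bar v,\Phi-\bar\Phi)(t_1)\|_{L^2\cap L^\infty(\Omega_{t_1})}=o(1). \tag{10}
$$
Indeed, (7) and the chain rule express $\partial^\alpha(v,\Phi-y_1)(t_1)$ as a smooth function of $\delta$, of the derivatives of $U$ of order at most $m$ at $(t_1,\bar\Phi,y')$, and of the spatial derivatives of $\bar\Phi(t_1)-y_1$. This function vanishes when the last two groups of arguments vanish. Replacing $(\delta,U)$ by $(0,W_k)$ gives the corresponding derivative of $(\bar v,\bar\Phi-y_1)$. The map $y\mapsto(\bar\Phi(t_1,y),y')$ is a fixed diffeomorphism, equal to the identity outside a compact set. So Lemma 3 gives (10).

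### The bootstrap assumption

Assume that on an interval $[t_1,t^\sharp)$, with $t^\sharp\le\min(T,t_1+9\sigma)$, the solution of (7) exists on $\Omega_t$ and satisfies
$$
\mu>0,\qquad|\partial^\alpha(v-\bar v,\Phi-\bar\Phi)|\le\varepsilon\quad\text{for }|\alpha|\le m/2+1. \tag{B}
$$
Then derivatives of $(v,\Phi-y_1)$ of order at most three are $O_0(1)$, and first derivatives of $A^\nu$, $N$ and $r$ are $O_0(\delta)$. For small $\delta$ we have $A^0\ge\frac12I$ and, for all $z\in\mathbb R^n$,
$$
\operatorname{dist}(z,\mathbb Rr)\le C_0|Nz|,\qquad |z|\le C_0\big(|Nz|+|r\cdot A^0z|\big). \tag{11}
$$

Let $\mathcal K=\operatorname{supp}w_0\subset\{|y_1|\le R_0\}$ and $\omega=\tau'(T_*)/\tau(T_*)>0$. Outside $\mathcal K$ we have $\mu>1/2$.

At $t=T_*$ we have $\bar\mu\ge0$, so Taylor's formula gives $|\nabla_y\bar\mu|^2\le C_0\bar\mu$. At that time also $\partial_t\bar\mu=-\omega(1-\bar\mu)$. Since $|t-T_*|\le8\varepsilon$, assumption (B) gives, for small $\varepsilon$,
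$$
|\nabla_y\mu|^2\le C_0(\mu+\varepsilon),\qquad\text{and}\qquad \partial_t\mu\le-\omega/4,\quad|\partial_1v|\ge c_0\quad\text{where }\mu\le\tfrac12. \tag{12}
$$
The last bound holds because $\gamma\tau\,\partial_1w_0=\bar\mu-1$.

Let $\mu_*(t)=\min_{\Omega_t}\mu$. By (3), $\mu_*(t_1)=1-\tau(t_1)/\tau(T_*)$. For small $\sigma$, the minimum is attained in $\mathcal K$ throughout, and
$$
\omega\sigma/2\le\mu_*(t_1)\le2\omega\sigma,\qquad -C_0\le\mu_*'\le-\omega/4\quad\text{a.e.} \tag{13}
$$

## 4. A transversality identity

Let
$$\mathcal L=\mu A^a\partial_a+\delta^{-1}N\partial_1 .$$
The usual energy flux across a level set of $y_1$ is given by $N$, which is indefinite for an intermediate speed. We construct another flux, which is positive on the transversal part of a time derivative.

**Lemma 4.** *Assume (B). Let $P_a$, for tangential $a$, be $C^1$ functions with values in $\mathbb R^n$. Suppose that, pointwise and for all $a,b$,*
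$$|P_a|+|\mathcal LP_a|+\mu|\partial_aP_b-\partial_bP_a|\le\Theta .$$
*Then there are quadratic forms $\mathcal F$ and $Q^a$ in $(P_b)_b$, with coefficients $O_0(1)$, such that*
$$
|\partial_1\mathcal F+\delta\,\partial_a(\mu Q^a)|\le C_0\delta\,\Theta^2,\qquad
\mathcal F\ge c_0|NP_0|^2-C_0\sum_j|P_j|^2 .
$$

*Proof.* If $n=1$, then $N=0$ and we take $\mathcal F=Q^a=0$. Otherwise let $R$ be the matrix whose columns are $r$ and a fixed orthonormal basis of $r_0^\perp$. In blocks of sizes $1$ and $n-1$, write
$$
R^{\mathsf T}NR=\begin{pmatrix}0&0\\0&\hat N\end{pmatrix},\qquad
R^{\mathsf T}A^aR=\begin{pmatrix}p^a&(q^a)^{\mathsf T}\\ q^a&\hat A^a\end{pmatrix},\qquad
R^{-1}P_a=\begin{pmatrix}\pi_a\\ z_a\end{pmatrix}.
$$
The matrix $\hat N$ is symmetric with bounded inverse. First derivatives of all these coefficients are $O_0(\delta)$.

Write $\equiv$ for equality up to $O_0(\Theta)$ in linear expressions, and up to $O_0(\Theta^2)$ in quadratic ones. Set
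$$f=p^b\pi_b+q^b\cdot z_b,\qquad h=\hat N^{-1}(q^b\pi_b+\hat A^bz_b).$$
By hypothesis, $\mu\partial_a(\pi_b,z_b)\equiv\mu\partial_b(\pi_a,z_a)$. The two block rows of $R^{\mathsf T}\mathcal LP_a\equiv0$ therefore read
$$
\mu\partial_af\equiv0,\qquad\delta^{-1}\partial_1z_a\equiv-\mu\partial_ah. \tag{14}
$$

Define the symmetric matrices
$$K^{ab}=K^{ba}=\tfrac12\big(p^a\hat A^b+p^b\hat A^a-q^a(q^b)^{\mathsf T}-q^b(q^a)^{\mathsf T}\big).$$
The first relation in (14) gives
$$
\begin{aligned}
\mu p^a\partial_a(\hat Nh)&\equiv\mu\big[p^a\partial_a(\hat Nh)-q^a\partial_af\big]\\
&\equiv\mu\big[(p^aq^b-q^ap^b)\partial_a\pi_b+(p^a\hat A^b-q^a(q^b)^{\mathsf T})\partial_az_b\big]
\equiv\mu K^{ab}\partial_az_b .
\end{aligned}\tag{15}
$$
In the last step, the parts antisymmetric in $(a,b)$ drop out.

Put $\mathcal F=z_a\cdot K^{ab}z_b$. By (14) and (15),
$$
\begin{aligned}
\delta^{-1}\partial_1\mathcal F&\equiv-2\mu\,\partial_ah\cdot K^{ab}z_b\\
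&\equiv-\partial_a(2\mu\,h\cdot K^{ab}z_b)+2\mu p^a\,h\cdot\partial_a(\hat Nh)\\
&\equiv-\partial_a\big(\mu\,[\,2h\cdot K^{ab}z_b-p^a\,h\cdot\hat Nh\,]\big).
\end{aligned}
$$
Take $Q^a$ to be the expression in square brackets.

Finally, $K^{00}=p^0\hat A^0-q^0(q^0)^{\mathsf T}$ is $p^0$ times a Schur complement of $R^{\mathsf T}A^0R$. It is therefore uniformly positive definite. Since $|NP_0|\le C_0|z_0|$, the lower bound for $\mathcal F$ follows from Young's inequality. ∎

## 5. The top-order estimate

**Proposition 5.** *There is an integer $L\ge1$, depending only on the system and $\varphi$, with the following property. For any even $m\ge 10$, if $\eta,\varepsilon,\sigma,\varepsilon_0$ are successively chosen small enough, then (B) implies*
$$\sum_{|\beta|\le m-1}\|\partial^\beta(v,\Phi-y_1)\|_{L^2(\Omega_t)}\le C\mu_*(t)^{\frac12-L}.$$

*Proof.* Use the weighted derivatives
$$Z_0=\eta^2\partial_0,\qquad Z_1=\partial_1,\qquad Z_j=\eta\,\partial_j.$$
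For $|\alpha|=m$, define the good unknowns
$$\psi_\alpha=\mu^{-1}Z^\alpha\Phi,\qquad V_\alpha=Z^\alpha v-\psi_\alpha\partial_1v.$$
Define, pointwise,
$$
G^2=\sum_{|\alpha|=m}(|V_\alpha|^2+\psi_\alpha^2),\qquad
H^2=\sum_{|\beta|\le m-1}|\partial^\beta(v,\Phi-y_1)|^2,\qquad
J^2=\sum_{|\alpha|=m,\ \alpha_0\ge1}|NV_\alpha|^2 .
$$
For $|\alpha|=m$ we have
$$
|Z^\alpha v|\le C_0(|V_\alpha|+|\psi_\alpha|)\le C_0G,\qquad|\partial^\alpha\Phi|\le C\mu G. \tag{16}
$$

**Step 1: the differentiated equations.** Apply $Z^\alpha$ to (8). In each resulting product, at most one factor is a derivative of $(v,\Phi)$ of order greater than $m/2+1$. By (B) and (16), the following terms are $O(\mu G+H)$:

- terms containing only derivatives of order at most $m-1$;
- terms containing a derivative of $\Phi$ of order exactly $m$;
- terms containing a derivative of $v$ of order exactly $m$ and an undifferentiated factor $\mu$.

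Let $\Psi=Z^\alpha\Phi$, and let $e_\nu$ denote the unit multi-indices. The remaining terms give
$$
\mathcal LZ^\alpha v+(\partial_1\Psi)Y-(\partial_a\Psi)A^a\partial_1v
=-(d_v\tilde N\,Z^\alpha v)\partial_1v-\sum_{\nu=0}^d\alpha_\nu(\mathrm I_\nu+\mathrm{II}_\nu)+O(\mu G+H), \tag{17}
$$
where
$$
\mathrm I_\nu=(Z_\nu\mu)A^a\partial_aZ^{\alpha-e_\nu}v,\qquad \mathrm{II}_\nu=(Z_\nu\tilde N)Z^{\alpha-e_\nu+e_1}v .
$$

Put $g=\mu^{-1}\partial_1v$. Then (8) says that $\delta^{-1}Ng=-Y$, so
$$\mathcal L(\Psi g)=\Psi\mathcal Lg+(\partial_a\Psi)A^a\partial_1v-(\partial_1\Psi)Y.$$
Thus the left side of (17) equals $\mathcal LV_\alpha+\Psi\mathcal Lg$.

Both $\mu A^a\partial_ag$ and $\delta^{-1}N\partial_1g=-\partial_1Y-(\partial_1\tilde N)g$ are $O_0(\mu^{-1})$. Hence $\Psi\mathcal Lg=O_0(|\psi_\alpha|)$, and
$$
\mathcal LV_\alpha=-\sum_\nu\alpha_\nu(\mathrm I_\nu+\mathrm{II}_\nu)+O_0(|V_\alpha|+|\psi_\alpha|)+O(\mu G+H). \tag{18}
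$$
In particular $\mathcal LV_\alpha=O(G+H)$.

Next let $\mathcal T=\partial_t-(\partial_{\xi_j}\Lambda_\delta)\partial_j$. Differentiating (7) gives
$$\mathcal T\Psi=d_v\Lambda_\delta\,Z^\alpha v+O(\mu G+H),\qquad \mathcal T\mu=d_v\Lambda_\delta\,\partial_1v.$$
Therefore
$$
\mu\mathcal T\psi_\alpha=d_v\Lambda_\delta\,V_\alpha+O(\mu G+H). \tag{19}
$$

**Step 2: the energy inequality.** Integrals are over $\Omega_t$ unless otherwise indicated. Set
$$E=\sum_{|\alpha|=m}\int\mu\,(V_\alpha\cdot A^0V_\alpha+\psi_\alpha^2),\qquad D=\int H^2 .$$
By symmetry of the matrices,
$$
\partial_a(\mu V\cdot A^aV)+\partial_1(\delta^{-1}V\cdot NV)=2V\cdot\mathcal LV+O_0(|V|^2).
$$
The boundary of $\Omega_t$ moves inward with speed $S/\delta$. On it $\mu>1/2$, so $S\mu A^0\pm N\ge0$ and the boundary terms have the favorable sign. The same is true for (19), since $\mathcal T$ contains no $\partial_1$.

We sum over $\alpha$ and use $CGH\le G^2+C^2H^2$. The $O_0$ terms in (18) and the first term on the right of (19) involve only the index $\alpha$, so summing them introduces no dependence on $m$. We obtain
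$$
E'\le C_0\int G^2+C(E+D)+2\sum_{\alpha,\nu}\alpha_\nu\int\big(|V_\alpha\cdot\mathrm I_\nu|+|V_\alpha\cdot\mathrm{II}_\nu|\big). \tag{20}
$$

**Step 3: the terms whose coefficients grow with $m$.** There are four cases.

*The terms $\mathrm I_\nu$ with $\nu\ge1$.* By (12), their total contribution to the integrand is at most
$$C(\mu+\varepsilon)^{1/2}G^2\le G^2+C^2(\mu+\varepsilon)G^2.$$
For small $\varepsilon$, this is at most $2G^2+C\mu G^2$.

*The terms $\mathrm{II}_\nu$ with $\nu\ne1$.* Here $|Z_\nu\tilde N|\le C_0\eta$, so they contribute at most $C_m\eta G^2$.

*The term $\mathrm{II}_1$.* It occurs only when $\alpha_1\ge1$. Apply $Z^{\alpha-e_1}$ to $N\partial_1v=-\delta\mu Y$. Since $\partial N=\delta\,\partial\tilde N$, we get $NZ^\alpha v=O(\delta(G+H))$. The same bound then holds for $NV_\alpha$.

By (11), both $Z^\alpha v$ and $V_\alpha$ lie within $O(\delta(G+H))$ of $\mathbb Rr$. The second identity in (9) now gives
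$$|V_\alpha\cdot\mathrm{II}_1|=|V_\alpha\cdot(\partial_1\tilde N)Z^\alpha v|\le C\delta(G^2+H^2).$$

*The term $\mathrm I_0$.* It occurs only when $\alpha_0\ge1$, and equals
$$\mathrm I_0=(\partial_t\mu)\big(A^0Z^\alpha v+\eta A^jZ^{\alpha-e_0+e_j}v\big).$$
Applying $\eta^2Z^{\alpha-e_0}$ to $r\cdot Y=0$ gives
$$|r\cdot A^0Z^\alpha v|\le C_0\eta G+C(\mu G+H).$$
Also $NZ^\alpha v=NV_\alpha-\delta\mu\psi_\alpha Y$. Hence (11) yields
$$|\mathrm I_0|\le C_0(J+\eta G)+C(\mu G+H).$$
We use this bound where $|y_1|\le R_0$, together with $C_mGJ\le G^2+C_m^2J^2$. Elsewhere $\mu>1/2$, and simply $|\mathrm I_0|\le C\mu G$.

Choose $\eta$ so that $C_m\eta\le1$, and then take $\varepsilon$ and $\delta$ small. Since $\Omega_t$ shrinks, we also have
$$D'\le C\int H(G+H)\le\int G^2+CD.$$
Combining these bounds with (20) gives
$$
(E+D)'\le C_0\int G^2+C_m\int_{|y_1|\le R_0}J^2+C(E+D). \tag{21}
$$

**Step 4: absorbing $J$.** For each $|\beta|=m-1$, set
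$$P_a=\partial_aZ^\beta v-(\partial_aZ^\beta\Phi)\,g.$$
Thus $P_0=\eta^{-2}V_{\beta+e_0}$ and $P_j=\eta^{-1}V_{\beta+e_j}$. The highest derivatives cancel in the curl:
$$\partial_aP_b-\partial_bP_a=(\partial_aZ^\beta\Phi)\partial_bg-(\partial_bZ^\beta\Phi)\partial_ag .$$
By (16) and $|\partial g|\le C_0\mu^{-2}$, this is $O(G/\mu)$. Together with (18), this shows that Lemma 4 applies with $\Theta=C(G+H)$.

Multiply the resulting forms by $\eta^4$ and sum over $\beta$. We obtain $\mathbf F$ and $\mathbf Q^a$, both $O(G^2)$, such that
$$
|\partial_1\mathbf F+\delta\,\partial_a(\mu\mathbf Q^a)|\le C\delta(G^2+H^2),\qquad\mathbf F\ge c_0J^2-C_0\eta^2G^2. \tag{22}
$$

Fix a smooth function $\chi_1$ such that $\chi_1'$ has compact support, $0\le\chi_1'\le1$, and $\chi_1'=1$ on $[-R_0,R_0]$. Fix $\chi_2\in C_c^\infty(-\ell/2,\ell/2)$ equal to $1$ near $0$. The weight $\chi(y_1)=\chi_1(y_1)\chi_2(\delta y_1)$ is bounded and vanishes near $\partial\Omega_t$. It satisfies $\chi'=\chi_1'+O_0(\delta)$.

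Multiply the divergence expression in (22) by $\chi$ and integrate by parts. With $\mathcal I=\int\chi\mu\mathbf Q^0$, we get
$$\int\chi_1'\mathbf F\le\delta\,\mathcal I'+C\delta\int(G^2+H^2),\qquad|\mathcal I|\le CE.$$
The lower bound in (22) then gives
$$
c_0\int_{|y_1|\le R_0}J^2\le\delta\,\mathcal I'+(C_0\eta^2+C\delta)\int G^2+C\delta D. \tag{23}
$$

**Step 5: conclusion.** With $C_m$ as in (21), put
$$\mathcal E=E+D-c_0^{-1}C_m\delta\,\mathcal I.$$
Require also $C_m\eta^2\le1$. For small $\delta$ we have $\frac12(E+D)\le\mathcal E\le2(E+D)$. By (21) and (23),
$$
\mathcal E'\le C_0\int G^2+C\mathcal E\le\Big(\frac{C_0}{\mu_*}+C\Big)\mathcal E .
$$
The last constant $C_0$ does not depend on $m$. Choose an integer $L\ge1$ with $2L-1\ge4C_0/\omega$. By (13),
$$
\mathcal E(t)\le C\,\mathcal E(t_1)\Big(\frac{\mu_*(t_1)}{\mu_*(t)}\Big)^{2L-1}.
$$
The model $(\bar v,\bar\Phi)$ is smooth across $T_*$. So for small $\varepsilon_0$, (10) gives $\mathcal E(t_1)\le C/\mu_*(t_1)$, with $C$ independent of $\sigma$. Therefore $D\le C\mu_*^{1-2L}$. ∎

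## 6. Proof of Theorem 1

**Closing the bootstrap.** Take $m=2(L+d+3)$, and set
$$D_i(t)=\sum_{|\beta|\le i}\|\partial^\beta(v,\Phi-y_1)\|_{L^2(\Omega_t)}.$$
These norms include time derivatives, and $\Omega_t$ shrinks. So (10) gives
$$D_{i-1}(t)\le C+C\int_{t_1}^tD_i,\qquad i\le m-1.$$
By (13), $\int_{t_1}^t\mu_*^{-p}\le C\mu_*(t)^{1-p}$ for $p\ge3/2$, and $\int_{t_1}^t\mu_*^{-1/2}\le C$. Starting from Proposition 5 and descending $L$ times, we obtain $D_{m-1-L}\le C$.

The slabs $\Omega_t$ have width at least $1$, so Sobolev embedding holds on them uniformly. Hence all derivatives of $(v,\Phi-y_1)$ of order at most $m-1-L-d=m/2+2$ are bounded by $C$. Integrating in time from $t_1$ and using (10), we find
$$|\partial^\alpha(v-\bar v,\Phi-\bar\Phi)|\le o(1)+C\sigma\le\varepsilon/2,\qquad|\alpha|\le m/2+1,$$
once $\sigma$ and then $\varepsilon_0$ are small. This improves (B).

**The gradient.** The chain rule gives
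$$
\partial_{x_1}u=\mu^{-1}\partial_1v,\qquad\partial_{x_a}u=\delta\,\partial_av-\delta(\partial_a\Phi)\mu^{-1}\partial_1v. \tag{24}
$$
By (12), the supremum of $|\nabla u|$ over the image of $\Omega_t$ is comparable to $1/\mu_*(t)$. By (8) and (11), $\partial_1v=(r\cdot\partial_1v)r+O_0(\delta\mu)$. Inserting this in (24) proves the formula in (c).

**Finite lifespan.** Let $t^\sharp\le\min(T,t_1+9\sigma)$ be maximal such that (B) holds on $[t_1,t^\sharp)$. By (10), $t^\sharp>t_1$. By (13), $t^\sharp\le t_1+8\sigma$.

Suppose $t^\sharp<T$. Then $\nabla u$ is bounded up to $t^\sharp$, so $\mu_*$ stays away from zero. The $C^2$ bound lets us continue $\Phi$ past $t^\sharp$, and the improved estimate lets us continue (B). This contradicts maximality. Hence
$$T=t^\sharp\in(T_*-\sigma,\,T_*+7\sigma].$$
We may take $\sigma$ arbitrarily small without changing $s$, which proves (a). If there are several critical indices, we use the largest $L$ and common parameters. The conclusion then holds for each of them.

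**The exterior.** Return to the original frame and let
$$\mathcal O_t=\{x:\ |x_1-\lambda_kt|\ge\ell/4+S(t-t_1)\text{ for every critical }k\}.$$
For small $\delta$, the image of the slab $\Omega_t$ belonging to $k$ contains $\{|x_1-\lambda_kt|\le\ell/2\}$. So these images, which are disjoint, together with $\mathcal O_t$ cover $\mathbb R^d$.

The shifted critical profiles vanish on $\mathcal O_{t_1}$, and the other profiles are smooth on $[0,T_*]$. By Lemma 2, the $H^{2d+2}$ norm of $U(t_1)$ on $\mathcal O_{t_1}$, in the variables $X$, is at most $C_0$. This bound is independent of $\sigma$.

Apply the energy estimate for (4) on $\mathcal O_t$, as in Lemma 2 but with spatial derivatives only. The boundary terms have the favorable sign by the choice of $S$. In the variables $X$, the components of $\mathcal O_t$ are half-spaces or slabs of width at least $1$, so all constants are uniform in $\delta$. The norm therefore stays bounded for a time $c_0$. Taking $9\sigma<c_0$, we get $|u|\le C_0\delta$ and $|\nabla u|\le C_0$ on $\mathcal O_t$ for $t_1\le t<T$.

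**Blow-up.** The exterior bound, (B) and Lemma 2 give $|u|\le C_0\delta$ on $[0,T)$. By the continuation criterion, $\nabla u$ is unbounded as $t\to T$. Hence $\mu_*(t)\to0$ in at least one critical slab.

By (13), $\mu_*\ge\omega(T-t)/4$ in every critical slab, and $\mu_*\le C_0(T-t)$ in that one. This proves (b). The bounds on derivatives of order up to $m/2+2$ give the $C^3$ extension to $t=T$, which completes (c). ∎

The zeros of $\mu$ lie in $\mathcal K$. Thus the singular points lie in a ball whose radius depends only on the system and $\varphi$.

## 7. Applications

We repeatedly use the following observation.

**(∗)** A function supported in $|X_1|\le C/\delta$, $|X'|\le C$, whose derivatives $(X_1\partial_1)^i\partial^\beta$ are all $O(\delta)$, has norm $\|\cdot\|_s=O(\delta^{1/2})$.

Below, $\chi$ denotes a compactly supported smooth cutoff equal to $1$ near the origin.

### Arbitrary backgrounds

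**Corollary 6.** *Let $\bar u(x)$ be smooth, and let $A^\nu(t,x,u)\partial_{x_\nu} u=F(t,x,u)$ be a smooth symmetric hyperbolic system near $(0,0,\bar u(0))$. Suppose that at this point $(A^0)^{-1}A^1$ has a simple eigenvalue $\lambda$, with eigenvector $r_0$, such that $d_u\lambda\,r_0\ne0$. Then there are smooth local data, arbitrarily close to $\bar u$ in the uniform norm, whose solutions form a shock arbitrarily near the origin. This persists under $C^s$-small smooth perturbations of the data.*

*Proof.* Assume $\bar u(0)=0$ and fix $c\ne\lambda$. Introduce unknowns $\rho\in\mathbb R$ and $\zeta\in\mathbb R^{1+d}$, and consider
$$
A^\nu(\zeta,\tilde u)\partial_{x_\nu}\tilde u=\rho F(\zeta,\tilde u),\qquad(\partial_t+c\partial_{x_1})\rho=0,\qquad(\partial_t+c\partial_{x_1})\zeta=\rho\,(1,c,0,\dots,0).
$$
This system has the form (1). The eigenvalue $\lambda$ is still simple, with $\gamma\ne0$ and $\kappa=0$. For $0\not\equiv w_0\in C_c^\infty$, take the data
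$$\tilde u=\chi(x)\bar u(\delta^2x)+\delta w_0(x_1/\delta,x')r_0,\qquad\rho=\delta^2\chi(x),\qquad\zeta=\delta^2\chi(x)(0,x).$$
By (∗), Theorem 1 applies with $\varphi=(w_0r_0,0,0)$. All other profiles vanish.

Choose $\chi=1$ on a ball whose domain of determinacy contains the singular points. In that domain $\rho=\delta^2$ and $\zeta=\delta^2(t,x)$. Thus $u(t,x)=\tilde u(t/\delta^2,x/\delta^2)$ is the required solution. Stability follows because the hypothesis of Theorem 1 is open. ∎

### Magnetohydrodynamics

Consider three-dimensional ideal compressible MHD for a polytropic gas with exponent $\gamma_g>1$. Use the standard symmetric form in pressure, velocity, magnetic field $B$ and entropy, which propagates $\operatorname{div}B=0$. Take a constant state at rest, with positive density and pressure, and with $\bar B_1\ne0$ and $\bar B'\ne0$.

**Corollary 7.** *Theorem 1 applies to every profile $\varphi$ with a nonzero fast or slow magnetosonic component. If $\varphi_{B_1}=0$, the resulting open sets contain divergence-free data for all small $\delta$. In particular, both fast and slow shocks form stably without symmetry.*

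*Proof.* Let $a$ be the sound speed, and let $b$ and $b_1$ be $|\bar B|$ and $|\bar B_1|$ divided by the square root of the density. The speeds are $0$ (double), $\pm b_1$, $\pm c_s$ and $\pm c_f$, where $c_s$ and $c_f$ solve
$$c^4-(a^2+b^2)c^2+a^2b_1^2=0.$$
The numbers $a^2$, $b_1^2$ and $b^2$ lie strictly between $c_s^2$ and $c_f^2$. So all nonzero speeds are simple.

At nearby states the double eigenvalue equals the first velocity component. Its eigenvectors have no velocity component, so its profile equation (2) is linear.

The magnetosonic speeds are genuinely nonlinear. Indeed, along the corresponding eigenvector, the derivative of the speed with respect to the logarithm of the density is
$$\frac c2\cdot\frac{(\gamma_g+1)(c^2-b^2)+3(c^2-a^2)}{(c^2-b^2)+(c^2-a^2)}\ne0 .$$
Since $F=0$, the hypotheses of Theorem 1 hold.

For the constraint, put
$$Z=\delta^2\chi(x_1)\int_{-\infty}^{x_1/\delta}\varphi_{B'}(X_1,x')\,dX_1,\qquad B-\bar B=(-\operatorname{div}'Z,\ \partial_{x_1}Z).$$
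Then $\operatorname{div}B=0$. Taking the other components of $U_0$ equal to those of $\varphi$, we have $\|U_0-\varphi\|_s=O(\delta^{1/2})$ by (∗). ∎

### Elasticity

Consider $\partial_t^2z=\operatorname{div}\mathcal W'(\nabla z)$ in three dimensions. Assume that the material is isotropic, frame indifferent and stress free, with wave speeds $c_P>c_S>0$. Assume the genuine nonlinearity condition
$$\frac{d^3}{d\theta^3}\mathcal W(\theta\, e_1\otimes e_1)\Big|_{\theta=0}\ne0.$$

**Corollary 8.** *Let $f,h\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ with $(f_1,h_1)\not\equiv0$. For small $\delta$, the data*
$$z=\delta^2\chi(x_1)\int_{-\infty}^{x_1/\delta}h(X_1,x')\,dX_1,\qquad\partial_tz=\delta f(x_1/\delta,x')$$
*form a shock: $\partial z$ stays $O(\delta)$ and $\partial^2z$ blows up. So do all smooth perturbations that are supported in a fixed ball and are sufficiently small in $H^{s+1}\times H^s$.*

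*Proof.* Add to $\mathcal W(H)$ a multiple of the null Lagrangian $(\operatorname{tr}H)^2-\operatorname{tr}(H^2)$, so that its quadratic part becomes
$$\tfrac12c_S^2|H|^2+\tfrac12(c_P^2-c_S^2)(\operatorname{tr}H)^2.$$
The system for $u=(\partial_tz,\nabla z)$ is then symmetric hyperbolic, with $A^0=\operatorname{diag}(I,\mathcal W'')$. It propagates the constraint that the second component of $u$ is a gradient.

The speeds are $\pm c_P$ (simple), $\pm c_S$ (double) and $0$. The zero eigenvalue persists with constant multiplicity at nearby states, so its profile equation is linear.

For a nonzero speed, the quadratic term in (2) is a nonzero multiple of $\mathcal W'''(0)$ restricted to matrices $p\otimes e_1$, where $p$ ranges over the polarizations of that speed. For shear waves $p\perp e_1$. Rotation by $\pi$ about $e_1$ sends $p\otimes e_1$ to its negative, so this term vanishes. For pressure waves it is nonzero by assumption. Theorem 1 and (∗) now apply with $\varphi=(f,h\otimes e_1)$. ∎

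### The Einstein–Euler system

**Corollary 9.** *Consider the Einstein–Euler equations in $3+1$ dimensions, with energy density $e>0$ and pressure $p=c^2e$, where $0<c<1$. On a ball there is a nonempty set of smooth solutions of the constraints, relatively open in a $C^{s+1}$ topology, whose developments form a shock in wave coordinates. The fluid variables and the derivatives of the metric up to second order stay bounded, while $\partial e$ blows up.*

*Proof.* Write the field equations as $\operatorname{Ric}-\frac12Rg=\rho\,\mathbf T$. A constant $\rho>0$ can be absorbed into $e$. We regard $\rho$ as an unknown satisfying $\partial_t\rho=0$.

We use the standard reduction in wave coordinates [FM, CB]. The reduced equations form a symmetric hyperbolic system for $g$, $\partial g$ and the fluid variables. Its principal part is block diagonal, with a metric block and a fluid block. If the constraints and the gauge condition hold initially on a ball, its solution solves the full equations in the domain of determinacy of that ball.

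Expand about the Minkowski metric, a fluid at rest with $e=1$, and $\rho=0$. The system then has the form (1), with speeds $0$, $\pm1$ and $\pm c$. The speed $c$ is simple. It is genuinely nonlinear, because it equals $(v_1+c)/(1+cv_1)$ for a fluid with velocity $v_1e_1$, and its eigenvector has a nonzero $v_1$ component. Also $\kappa=0$, because the fluid source terms vanish when $\partial g=0$.

Take $\varphi=w_0r_0$ with $w_0\not\equiv0$, and fix $\delta<\varepsilon_0/2$. It remains to approximate this pulse by solutions of the constraints with $\rho>0$.

On a large ball, seek the spatial metric and the second fundamental form as $\phi^4\delta_{ij}$ and $\phi^{-2}(\mathbb LZ)_{ij}$, where $\mathbb L$ is the Euclidean conformal Killing operator. Prescribe the fluid data in the orthonormal frame $\phi^{-2}\partial_i$ to be those of the pulse. Let $\mathsf E$ and $\mathsf J$ be the corresponding energy and momentum densities. Up to the sign convention for $\mathsf J$, the constraints are
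$$-8\Delta\phi=\phi^{-7}|\mathbb LZ|^2+2\rho\,\phi^5\mathsf E,\qquad\operatorname{div}\mathbb LZ=\rho\,\phi^8\mathsf J .$$
Impose $\phi=1$ and $Z=0$ on the boundary.

For $\rho=0$, the pair $(1,0)$ is a solution. The linearization there is $(-8\Delta,\ \Delta+\frac13\nabla\operatorname{div})$, which is invertible with Dirichlet conditions. The implicit function theorem and elliptic regularity give smooth solutions for small $\rho>0$. They converge to $(1,0)$ in $C^{s+2}$ as $\rho\to0$.

Take lapse $1$ and shift $0$, and choose their time derivatives so that the gauge condition holds. Cut off $\rho$ and the metric perturbation near the boundary. For small $\rho$, the resulting data satisfy the hypothesis of Theorem 1. So do the data obtained in the same way from any nearby solution of the constraints. If the ball is large enough, the singular points lie in the domain of determinacy of the region where no cutoff was made.

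Because the principal part is block diagonal, $r$ has no metric components, and its $e$ component is nonzero. Theorem 1(b) and (c) then show that $\partial^2g$ stays bounded and $\partial e$ blows up. ∎

## References

- [AS] L. Abbrescia, J. Speck, *The relativistic Euler equations: ESI notes on their geo-analytic structures and implications for shocks in 1D and multi-dimensions*, Class. Quantum Grav. 40 (2023), 243001.
- [Al1] S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. PDE 14 (1989).
- [Al2] S. Alinhac, *Blowup for Nonlinear Hyperbolic Equations*, Birkhäuser, 1995.
- [Al3] S. Alinhac, *Blowup of small data solutions for a quasilinear wave equation in two space dimensions*, Ann. of Math. 149 (1999).
- [AR] D. Alterman, J. Rauch, *Nonlinear geometric optics for short pulses*, J. Differential Equations 178 (2002).
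- [ACY] X. An, H. Chen, S. Yin, *Low regularity ill-posedness for elastic waves driven by shock formation*, arXiv:2003.03195; *Low regularity ill-posedness and shock formation for 3D ideal compressible MHD*, arXiv:2110.10647.
- [AL] J. Anderson, J. Luk, *Shock formation for the Einstein–Euler system*, abstract R10.2, APS April Meeting, 2024.
- [BSV] T. Buckmaster, S. Shkoller, V. Vicol, *Formation of point shocks for 3D compressible Euler*, arXiv:1912.04429.
- [CX] Z. Chen, C. Xie, *Shock formation for the 2D rotating shallow water equations with non-zero vorticity*, arXiv:2502.20051.
- [CB] Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford, 2009.
- [Ch] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, EMS, 2007.
- [DXY] B. Ding, Z. Xin, H. Yin, *Shock formation for 3D steady supersonic flows with general short pulse data*, arXiv:2608.24599.
- [Di] M. Disconzi, *Recent developments in mathematical aspects of relativistic fluids*, arXiv:2308.09844.
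- [FM] A. Fischer, J. Marsden, *The Einstein evolution equations as a first-order quasi-linear symmetric hyperbolic system, I*, Comm. Math. Phys. 28 (1972).
- [Hö] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.
- [J1] F. John, *Formation of singularities in one-dimensional nonlinear wave propagation*, Comm. Pure Appl. Math. 27 (1974).
- [J2] F. John, *Formation of singularities in elastic waves*, Lecture Notes in Physics 195, Springer, 1984.
- [KWYY] S. Klainerman, Q. Wang, S. Yang, P. Yu, *Inevitable shock formation for 3-D compressible Euler flows*, arXiv:2608.09843.
- [LS] J. Luk, J. Speck, *Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity*, Invent. Math. 214 (2018).
- [Ma] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
- [MY] S. Miao, P. Yu, *On the formation of shocks for quasilinear wave equations*, Invent. Math. 207 (2017).
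- [RS] A. Rendall, F. Ståhl, *Shock waves in plane symmetric spacetimes*, Comm. PDE 33 (2008).
- [SV] S. Shkoller, V. Vicol, *The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions*, arXiv:2310.08564.
- [Si] T. Sideris, *Formation of singularities in solutions to nonlinear hyperbolic equations*, Arch. Rational Mech. Anal. 86 (1984).
- [S1] J. Speck, *Shock formation for 2D quasilinear wave systems featuring multiple speeds*, arXiv:1701.06728.
- [S2] J. Speck, *Multidimensional nonlinear geometric optics for transport operators with applications to stable shock formation*, arXiv:1709.04509.
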